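\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs,tikz-cd}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Om}{\Omega^{\bullet}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sZ}{\mathscr{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
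\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[De Rham cohomology of thickenings]{De Rham cohomology of thickenings and vanishing orders of primitives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be the subspace defined by an arbitrary ideal $I$ on a smooth complex variety of dimension $n$. The de Rham cohomology of $Z$ can be larger than its singular cohomology, and the classical remedy is to use all the thickenings $V(I^{k})$ at once. We show that one thickening is enough: a de Rham class on $Z$ is topological if and only if it extends to $V(I^{n})$.

Locally we prove a Brian\c{c}on--Skoda theorem for the Poincar\'e lemma. A closed holomorphic form of positive degree with coefficients in the integral closure of $I^{k}$ has a primitive with coefficients in $I^{k-n+1}$.

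We also show that the spectral sequence of the infinitesimal Hodge filtration degenerates at $E_{n+1}$. For a local complete intersection this is the derived Hodge-to-de Rham spectral sequence. All three bounds are optimal for every $n\geq 2$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a connected complex manifold or smooth complex variety of dimension $n\geq 1$, and let $I\neq 0$ be a coherent ideal on $X$. In the analytic case we assume that $I$ is a quotient of a vector bundle, which is always true locally. Write $Z_{k}$ for the subspace defined by $I^{k}$, put $Z=Z_{1}$, and let $H^{q}_{\dR}(Z_{k})$ be the hypercohomology of the complex of K\"ahler forms on $Z_{k}$. The classical theory compares these groups with singular cohomology in three steps.

\begin{enumerate}
\item If $Z$ is smooth, then $H^{q}_{\dR}(Z)=H^{q}(Z,\C)$, by the Poincar\'e lemma and Grothendieck's theorem \cite{Grothendieck}. Reiffen \cite{Reiffen} showed that this fails already for the plane curve germ $x^{4}+y^{5}+xy^{4}=0$.
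\item For any $Z$ there is a natural map
\[
\lambda\colon H^{q}(Z,\C)\longrightarrow H^{q}_{\dR}(Z_{k}),
\]
and it is injective by a theorem of Bloom and Herrera \cite{BloomHerrera}. We call the classes in its image \emph{topological}.
\item The de Rham complex of the formal completion of $X$ along $Z$ computes $H^{q}(Z,\C)$. For algebraic $Z$ this is due to Deligne, to Herrera and Lieberman \cite{HerreraLieberman}, and to Hartshorne \cite{Hartshorne}.
\end{enumerate}

The third step corrects the first at the price of infinitely many thickenings. When $Z$ is proper the groups $H^{q}_{\dR}(Z_{k})$ are finite dimensional, so their images in $H^{q}_{\dR}(Z)$ eventually shrink to the topological classes. This argument does not say when.

\begin{question}\label{question}
To which thickening $Z_{k}$ must a de Rham class on $Z$ extend in order to be topological? Can $k$ be bounded independently of the singularities of $Z$?
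\end{question}

Effective forms of the comparison theorem have been studied for smooth open varieties. Dimca \cite{Dimca} and Lairez \cite{Lairez} consider the pole order of primitives on a hypersurface complement, and Scheiblechner \cite{Scheiblechner} bounds the degrees of the forms needed on a smooth affine variety. For Question \ref{question} we know of no earlier bound valid for general $Z$. The main result of Section 3 answers it.

\begin{theorem}\label{thm intro thickenings}
For all $q\geq 0$ and $j\geq 1$, a class in $H^{q}_{\dR}(Z_{j})$ is topological if and only if it extends to $Z_{j+n-1}$. In particular,
\[
H^{q}(Z,\C)\simeq \im\bigl(H^{q}_{\dR}(Z_{n})\longrightarrow H^{q}_{\dR}(Z)\bigr).
\]
\end{theorem}

Here $Z$ need not be reduced, proper, or a local complete intersection.

Thickenings can also be organized by the \emph{infinitesimal Hodge filtration} of $\Om_{X}$,
\[
F^{m}:=\bigl(I^{m}\to I^{m-1}\Omega^{1}_{X}\to\cdots\to I^{m-n}\Omega^{n}_{X}\bigr),
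\]
where $I^{i}=\sO_{X}$ for $i\leq 0$. When $Z$ is a local complete intersection, the spectral sequence of $F$ is the derived Hodge-to-de Rham spectral sequence of $Z$, see \cite{Illusie}, \cite{Bhatt}. It can have infinitely many nonzero columns, so there is no formal reason for it to degenerate. For curves, He and Wang \cite{HeWang} study its degeneration at $E_{2}$ in relation to quasi-homogeneity. In Section 3 we prove:

\begin{theorem}\label{thm intro hodge}
For all $q\geq 0$ and $m\geq 1$, the image of $\HH^{q}(X,\Om_{X}/F^{m+n})$ in $\HH^{q}(X,\Om_{X}/F^{m})$ equals the image of $H^{q}(Z,\C)$. The spectral sequence of $F$ degenerates at $E_{n+1}$.
\end{theorem}

Section 4 treats the local counterpart. Brian\c{c}on and Skoda \cite{BrianconSkoda} proved that $\overline{I^{k}}\subseteq I^{k-n+1}$, where the bar denotes integral closure. It turns out that one can also integrate within this same loss of $n-1$.

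\begin{theorem}\label{thm intro primitive}
Let $I$ be a nonzero proper ideal of $\sO_{\C^{n},0}$ of analytic spread $\ell$, and let $k,p\geq 1$. Every closed $p$-form with coefficients in $\overline{I^{k}}$ has a primitive with coefficients in $I^{k-c}$, where $c=\min\{n-1,\ p+\ell-2\}$.
\end{theorem}

We close Section 4 by showing that a monodromy Jordan block of maximal size obstructs any improvement.

\begin{theorem}\label{thm intro sharp}
For every $n\geq 2$ there is a hypersurface in $\C^{n}$ for which neither the number $n-1$ in Theorems \ref{thm intro thickenings} and \ref{thm intro primitive}, nor the numbers $n$ and $n+1$ in Theorem \ref{thm intro hodge}, can be lowered.
\end{theorem}

The first three theorems all follow from Theorem \ref{thm kernel}, the main result of Section 2. On a principalization $Y$ of $I$, logarithmic forms can be integrated with no loss of vanishing order. The difficulty is to return to $X$, because the trace map does not respect powers of $I$. We therefore replace $\Om_{X}/F^{m}$ by a complex of vector bundles, in which the generators of $I$ are represented by new variables. The trace acts on this complex coefficient by coefficient. On $Y$ it contains a logarithmic subcomplex which is filtered by truncations of exact Koszul complexes. The error made by truncating is controlled by the dimensions of the fibers of $Y\to X$, through a lemma proved in Appendix A.

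Two of these ingredients are known. The complex of vector bundles is the derived de Rham complex of a Koszul algebra, cf.\ \cite{Illusie}, \cite{Bhatt}. An exact twisted Koszul complex on a blow-up is the basis of the algebraic proofs of the Brian\c{c}on--Skoda theorem by Lipman and Teissier \cite{LipmanTeissier} and by Ma, McDonald, R.G., and Schwede \cite{MMRS}. Our contribution is to make that argument compatible with the exterior derivative.

\section{The Koszul--de Rham Complex $R^{m}_{X}$}

\subsection{Hypotheses on $X$ and $I$.} \text{ }

We treat the two settings together. Varieties are separated and carry the Zariski topology, and manifolds are second countable. Cohomology with coefficients in $\C$ always refers to the classical topology.

\begin{convention}\label{convention}
We fix the following data.
\begin{enumerate}[(a)]
\item A surjection $g\colon\sE\to I$ from a locally free sheaf of rank $r$. On a smooth variety one always exists.
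\item A principalization $\pi\colon Y\to X$ of $I$, see \cite{Hironaka}, \cite{Wlodarczyk}. So $Y$ is smooth and connected, $\pi$ is proper (projective in the algebraic case) and an isomorphism over $X\setminus Z$, and $I\sO_{Y}=\sO_{Y}(-G)$, where $E:=G_{\mathrm{red}}$ has simple normal crossings.
\end{enumerate}
We identify $\pi_{*}\Omega^{a}_{Y}$ with $\Omega^{a}_{X}$. A subcomplex of $\Om_{X}$ is called \emph{coherent} if its terms are coherent $\sO_{X}$-submodules.
\end{convention}

\begin{remark}\label{remark vanishing}
We use three standard facts about coherent sheaves.
\begin{enumerate}[(a)]
\item Cohomology vanishes in degrees above the dimension of the support.
\item If $X$ is not compact (not proper, in the algebraic case), then cohomology on $X$ also vanishes in degree $n$, see \cite{Siu}, \cite{Kleiman}.
\item For $b\geq 1$ the sheaf $R^{b}\pi_{*}\mathscr{F}$ has support of dimension at most $n-1-b$. Indeed, the fibers over this support have dimension at least $b$, and their union is a proper closed subset of $Y$.
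\end{enumerate}
\end{remark}

\subsection{The Logarithmic Complexes $\sB_{k}$.} \text{ }

\begin{definition}
For $k\in\mathbb{Z}$ let
\[
\sB_{k}:=\Om_{Y}(\log E)(-kG-E),
\]
a complex under the exterior derivative.
\end{definition}

The complex $\sB_{0}$ consists of the regular forms whose restriction to each component of $E$ is zero. So $\sB_{k}\subseteq\Om_{Y}$ for $k\geq 0$. For a local section $h$ of $\sO_{Y}(-G)$ we have $dh\in\Omega^{1}_{Y}(\log E)(-G)$. Hence
\begin{equation}\label{eqn multiply}
h\,\sB_{k}\subseteq\sB_{k+1}\quad\text{and}\quad dh\wedge\sB_{k}\subseteq\sB_{k+1}.
\end{equation}

\begin{lemma}\label{lemma log}
\begin{enumerate}[(a)]
\item For $k\geq 0$ the inclusion $\sB_{k+1}\subseteq\sB_{k}$ is a quasi-isomorphism.
\item Let $k\geq 1$. If a form $\eta$ and its derivative $d\eta$ both lie in $\Om_{Y}(-kG)$, then $\eta$ lies in $\sB_{k}$.
\end{enumerate}
\end{lemma}

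\begin{proof}
(a) (Compare with Section 2 of \cite{EsnaultViehweg}.) The claim is local, and we may add one component $\{z=0\}$ of $E$ at a time. Let $A\geq E$ be a divisor supported on $E$. On the quotient of $\Om_{Y}(\log E)(-A)$ by $z\,\Om_{Y}(\log E)(-A)$, the Lie derivative along $z\partial_{z}$ is multiplication by the coefficient of $\{z=0\}$ in $A$, which is positive. By Cartan's formula it is also null-homotopic. So the quotient is acyclic.

(b) Locally write $\eta=h\eta_{0}$, where $h=\prod z_{i}^{e_{i}}$ is an equation of $kG$ and all $e_{i}\geq 1$. The form
\[
\frac{d\eta}{h}=\sum_{i}e_{i}\frac{dz_{i}}{z_{i}}\wedge\eta_{0}+d\eta_{0}
\]
is regular, so $z_{i}$ divides $dz_{i}\wedge\eta_{0}$ for each $i$. This says that $\eta_{0}$ restricts to zero on each component of $E$. Thus $\eta_{0}\in\sB_{0}$.
\end{proof}

\subsection{The Trace.} \text{ }

Let $\mathscr{F}$ be a locally free sheaf of finite rank on $X$ or $Y$. In the analytic case, let $\sK(\mathscr{F})$ be its Dolbeault complex with distribution coefficients. In the algebraic case, let $\sK(\mathscr{F})$ be its Cousin complex. This is a bounded resolution of $\mathscr{F}$ by fine, respectively flasque, sheaves. It is exact in $\mathscr{F}$ and functorial for differential operators. So $\sK$ can be applied to a bounded complex of locally free sheaves and differential operators, and we use the same symbol for the total complex.

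\begin{prop}\label{prop trace}
There is a morphism of double complexes
\[
\Tr\colon\pi_{*}\sK(\Om_{Y})\longrightarrow\sK(\Om_{X})
\]
which is linear over $\Om_{X}$, and for which $\Tr\circ\,\pi^{*}$ is the augmentation $\Om_{X}\to\sK(\Om_{X})$.
\end{prop}

\begin{proof}
In the analytic case $\Tr$ is the direct image of currents. In the algebraic case it is induced by the trace of residual complexes. That this commutes with $d$ is proved in Section II.2 of \cite{Hartshorne}, see also \cite{Yekutieli}. The last assertion holds because $\pi$ is an isomorphism away from a proper closed subset.
\end{proof}

\subsection{The Complexes $R^{m}_{X}$ and $\sS$.} \text{ }

\begin{definition}\label{def R}
Choose a local frame $\epsilon_{1},\dots,\epsilon_{r}$ of $\sE$ and put $g_{i}=g(\epsilon_{i})$. Let
\[
R_{X}:=\Om_{X}[y_{1},\dots,y_{r},\epsilon_{1},\dots,\epsilon_{r}]
\]
be the free graded-commutative $\Om_{X}$-algebra with $y_{i}$ in degree $0$ and $\epsilon_{i}$ in degree $-1$. Its differential is the derivation $D$ which extends $d$ and satisfies
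\[
D\epsilon_{i}=y_{i}-g_{i},\qquad Dy_{i}=dg_{i}.
\]
A monomial $\omega\,y^{\alpha}\epsilon^{\beta}$ with $\omega\in\Omega^{a}_{X}$ has degree $a-|\beta|$. We call $a$ its \emph{form degree} and $a+|\alpha|$ its \emph{weight}.

For another frame $\epsilon'=A\epsilon$ we have $g'=Ag$, and we set
\begin{equation}\label{eqn frame}
y':=D\epsilon'+g'=Ay+(dA)\epsilon.
\end{equation}
These substitutions glue the local algebras to a sheaf of differential graded algebras on $X$. They preserve the weight and the number $|\alpha|+|\beta|$, and they do not lower the form degree. The differential lowers neither the weight nor the form degree.

Let $R^{m}_{X}$ be the quotient of $R_{X}$ by the monomials of weight at least $m$. It is a bounded complex of locally free sheaves of finite rank. Let $L^{a}R^{m}_{X}$ be the subcomplex spanned by the monomials of form degree at least $a$. Define $R^{m}_{Y}$ and its filtration $L$ in the same way from $\pi^{*}\sE$, always using frames pulled back from $X$.
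\end{definition}

On subcomplexes and quotients of $\Om_{X}$, the symbol $L^{a}$ denotes the part in degrees at least $a$.

\begin{remark}\label{remark R}
\begin{enumerate}[(a)]
\item The substitution $y_{i}\mapsto g_{i}$, $\epsilon_{i}\mapsto 0$ is compatible with $D$ and with \eqref{eqn frame}. It gives a surjection of complexes $R^{m}_{X}\to\Om_{X}/F^{m}$ which maps $L^{a}$ onto $L^{a}$. Its composite with the natural map $\Om_{X}\to R^{m}_{X}$ is the projection.
\item Both $D$ and \eqref{eqn frame} are built from $d$ and from multiplication by forms on $X$. So applying Proposition \ref{prop trace} to the coefficient of each $y^{\alpha}\epsilon^{\beta}$ gives a morphism of $L$-filtered complexes
\[
\Tr\colon\pi_{*}\sK(R^{m}_{Y})\longrightarrow\sK(R^{m}_{X}).
\]
\end{enumerate}
\end{remark}

\begin{definition}\label{def S}
Fix integers $k\geq 1$ and $s\geq -1$, and put $m=k-s$. Allowing poles along $E$, let $\widetilde{\sS}\subseteq R^{m}_{Y}(*E)$ be given in a frame by
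\[
\widetilde{\sS}:=\bigoplus_{a+|\alpha|<m}\ \bigoplus_{\beta}\ \sB^{a}_{k-|\alpha|-|\beta|}\ y^{\alpha}\epsilon^{\beta}.
\]
By \eqref{eqn frame} this does not depend on the frame, and by \eqref{eqn multiply} it is stable under $D$. Let $\sS\subseteq\widetilde{\sS}$ be the subcomplex formed by the terms of degree at least $-s-1$. Both complexes are filtered by $L$.
\end{definition}

\begin{prop}\label{prop S}
With the notation of Definition \ref{def S}:
\begin{enumerate}[(a)]
\item $\sS\subseteq R^{m}_{Y}$, and the natural map $\Om_{Y}\to R^{m}_{Y}$ sends $\sB_{k}$ into $\sS$;
\item each $\gr_{L}^{a}\sS$ is a complex of $\sO_{Y}$-modules whose only cohomology is a coherent sheaf $\sZ_{a}$ in degree $-s-1$;
\item if $s\geq r-1$, then every $\sZ_{a}$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
A monomial of $\sS$ has $|\alpha|\leq m-1-a$ and $|\beta|\leq a+s+1$. So $|\alpha|+|\beta|\leq m+s=k$, and its coefficient lies in $\sB_{0}\subseteq\Om_{Y}$. The image of $\sB_{k}$ is the part with $\alpha=\beta=0$, which lies in degrees at least $0\geq -s-1$. This proves (a).

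Up to sign, the differential of $\gr_{L}^{a}\widetilde{\sS}$ is the $\sO_{Y}$-linear map $\sum_{i}(y_{i}-g_{i})\,\partial/\partial\epsilon_{i}$. Filter this complex by $|\alpha|$, which takes finitely many values. Each graded piece is, up to a shift, the tensor product of a locally free sheaf with the Koszul complex
\[
0\to\textstyle\bigwedge^{r}(\pi^{*}\sE)(rG)\to\cdots\to(\pi^{*}\sE)(G)\to\sO_{Y}\to 0.
\]
This complex is exact, because $\pi^{*}\sE\to\sO_{Y}(-G)$ is surjective. Hence $\gr_{L}^{a}\widetilde{\sS}$ is exact. Discarding its terms of degree less than $-s-1$ gives (b). If $s\geq r-1$ there are no such terms, which gives (c).
\end{proof}

\subsection{Descending Primitives from $Y$ to $X$.} \text{ }

We now come to the main result of the section.

\begin{theorem}\label{thm kernel}
Let $k,p\geq 1$ and $s\geq -1$ be integers with $s\geq\min\{r-1,\ n-p\}$. If $s=-1$, assume that $X$ is not compact. Let $\sA\subseteq\pi_{*}\sB_{k}$ be a coherent subcomplex. If a class in $\HH^{p}(X,\sA)$ vanishes in $\HH^{p}(Y,\sB_{k})$, then it vanishes in $\HH^{p}(X,\sA+F^{k-s})$.
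\end{theorem}

\begin{proof}
Put $m=k-s$ and $\sG=\sA+F^{m}$. The trace of a primitive on $Y$ gives an obstruction in $\HH^{p-1}(X,\Om_{X}/\sG)$. We factor this obstruction through $\sS$ and then show that it vanishes for reasons of dimension.

\textit{Step 1: The factorization.} Let $\sN$ be the kernel of the surjection $R^{m}_{X}\to\Om_{X}/\sG$ given by Remark \ref{remark R}(a). The map $\Om_{X}\to R^{m}_{X}$ sends $\sG$ into $\sN$. Put
\[
C_{1}=\Cone\bigl(\sA\to\pi_{*}\sK(\sB_{k})\bigr),\qquad C_{2}=\Cone\bigl(\sA\to\pi_{*}\sK(\sS)\bigr).
\]
By Proposition \ref{prop S}(a) the trace is defined on $\pi_{*}\sK(\sB_{k})$ and on $\pi_{*}\sK(\sS)$. Since $\Tr\circ\,\pi^{*}$ is the augmentation, it sends $\sA$ into $\sG$ in the first case and into $\sN$ in the second. So it induces the vertical maps in a commutative square of complexes
\begin{equation}\label{diagram}
\begin{tikzcd}
C_{1}\arrow[r]\arrow[d,"\chi_{1}"'] & C_{2}\arrow[d,"\chi_{2}"]\\
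\sK(\Om_{X})/\sG\arrow[r] & \sK(R^{m}_{X})/\sN.
\end{tikzcd}
\end{equation}
The bottom map is a quasi-isomorphism, because $\Om_{X}/\sG\to R^{m}_{X}/\sN$ is an isomorphism. The map $\chi_{2}$ respects the filtrations induced by $L$.

\textit{Step 2: The map $\HH^{p-1}(\chi_{2})$ is zero.} We check the two hypotheses of Lemma \ref{lemma filtered}. The augmentation $R^{m}_{X}\to\sK(R^{m}_{X})$ is injective and a quasi-isomorphism on each $\gr_{L}^{a}$. So $\gr_{L}^{a}$ of the target of $\chi_{2}$ is quasi-isomorphic to
\[
\gr_{L}^{a}(R^{m}_{X}/\sN)=(\Omega^{a}_{X}/\sG^{a})[-a].
\]
This is hypothesis (a) of the lemma.

For the source we have
\[
\gr_{L}^{a}C_{2}=\Cone\bigl(\sA^{a}[-a]\to\pi_{*}\sK(\gr_{L}^{a}\sS)\bigr),
\]
and the map in this cone is $\sO_{X}$-linear. Let $i\geq a\geq 0$ and put $b=i+s+1$. By Proposition \ref{prop S}(b), the sheaf $\sH^{i}(\gr_{L}^{a}C_{2})$ is a coherent quotient of $R^{b}\pi_{*}\sZ_{a}$. We must show that its cohomology vanishes in degree $p-1-i$.

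If $s\geq r-1$, the sheaf is zero by Proposition \ref{prop S}(c). Otherwise $s\geq n-p$, so that
\[
p-1-i=p+s-b\geq n-b.
\]
When $b\geq 1$, the vanishing follows from parts (a) and (c) of Remark \ref{remark vanishing}. When $b=0$ we have $s=-1$, so $X$ is not compact, and it follows from parts (a) and (b). Lemma \ref{lemma filtered} now applies.

\textit{Step 3: Conclusion.} By \eqref{diagram} and Step 2, the map $\HH^{p-1}(\chi_{1})$ is zero. Suppose $\eta\in\HH^{p}(X,\sA)$ vanishes in $\HH^{p}(Y,\sB_{k})$. Then $\eta$ is the boundary of some $\gamma\in\HH^{p-1}(X,C_{1})$. The image of $\eta$ in $\HH^{p}(X,\sG)$ is, up to sign, the boundary of $\chi_{1}(\gamma)=0$.
\end{proof}

\section{The Map $\lambda$}

In this section we use Theorem \ref{thm kernel} to recognize topological classes. We first prove a criterion for general quotients of $\Om_{X}$. We then apply it to the thickenings $Z_{k}$ and to the filtration $F$.

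\begin{definition}
Call a coherent subcomplex $\sU\subseteq\Om_{X}$ \emph{open} if it contains $F^{M}$ for some $M$. For open $\sU$ define
\[
\lambda\colon H^{q}(Z,\C)\longrightarrow\HH^{q}(X,\Om_{X}/\sU)
\]
as follows. In the analytic case $\lambda$ is induced by $\C_{Z}\to\Om_{X}/\sU$. In the algebraic case, Theorem IV.1.1 of \cite{Hartshorne} identifies $H^{q}(Z,\C)$, functorially in $(X,Z)$, with the hypercohomology of the $I$-adic completion of $\Om_{X}$. This completion maps to $\Om_{X}/\sU$. Classes in the image of $\lambda$ are called \emph{topological}.
\end{definition}

\begin{remark}\label{remark lambda}
\begin{enumerate}[(a)]
\item Classes coming from $\HH^{q}(X,\Om_{X})=H^{q}(X,\C)$ are topological.
\item For the pair $(Y,E)$ and $k\geq 0$, the map $\lambda\colon H^{q}(E,\C)\to\HH^{q}(Y,\Om_{Y}/\sB_{k})$ is an isomorphism. By Lemma \ref{lemma log}(a) the target does not depend on $k$. In the analytic case, it is standard that $\Om_{Y}/\sB_{0}$ resolves $\C_{E}$. In the algebraic case, pass to the limit over $k$.
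\item The map $H^{q}(Y,\C)\oplus H^{q}(Z,\C)\to H^{q}(E,\C)$ is surjective. This follows from the long exact sequences of the two pairs, since $H^{q+1}(X,Z;\C)\simeq H^{q+1}(Y,E;\C)$ and $\pi^{*}$ is injective on $H^{q+1}(X,\C)$.
\end{enumerate}
\end{remark}

\begin{prop}\label{prop criterion}
Let $\sU\subseteq\sV$ be open subcomplexes of $\Om_{X}$. Let $q\geq 0$, $k\geq 1$, and $s\geq -1$ be integers with $s\geq\min\{r-1,\ n-1-q\}$. Put $\sA=\sU\cap\pi_{*}\sB_{k}$ and suppose that:
\begin{enumerate}[(a)]
\item $\sH^{i}(\sU/\sA)=0$ for $i\leq q+1$;
\item $F^{k-s}\subseteq\sV$ in degrees at most $q$.
\end{enumerate}
Then the image of $\HH^{q}(X,\Om_{X}/\sU)\to\HH^{q}(X,\Om_{X}/\sV)$ is the space of topological classes.
\end{prop}

\begin{proof}
Topological classes lie in the image by the definition of $\lambda$. For the converse we may remove a point of $X\setminus Z$, and so assume that $X$ is not compact.

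By (a), any class in $\HH^{q}(X,\Om_{X}/\sU)$ lifts to a class $u\in\HH^{q}(X,\Om_{X}/\sA)$. The complex $\sA$ is open, since $F^{k+n+1}\subseteq\pi_{*}\sB_{k}$. By parts (b) and (c) of Remark \ref{remark lambda}, we can subtract a topological class from $u$ so that $\pi^{*}u\in\HH^{q}(Y,\Om_{Y}/\sB_{k})$ comes from $\HH^{q}(Y,\Om_{Y})$. The boundary $\partial u\in\HH^{q+1}(X,\sA)$ then vanishes in $\HH^{q+1}(Y,\sB_{k})$.

By Theorem \ref{thm kernel} with $p=q+1$, the class $\partial u$ vanishes in $\HH^{q+1}(X,\sV+F^{k-s})$. By (b), the quotient $(\sV+F^{k-s})/\sV$ lies in degrees greater than $q$. So $\partial u$ already vanishes in $\HH^{q+1}(X,\sV)$. Hence the image of $u$ in $\HH^{q}(X,\Om_{X}/\sV)$ comes from $\HH^{q}(X,\Om_{X})$, and it is topological by Remark \ref{remark lambda}(a).
\end{proof}

\subsection{The Thickenings $Z_{k}$.} \text{ }

The de Rham complex of $Z_{k}$ is the quotient of $\Om_{X}$ by the open subcomplex
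\[
\sJ_{k}:=I^{k}\Om_{X}+d(I^{k})\wedge\Om_{X}=I^{k}\Om_{X}+d(I^{k}\Om_{X}).
\]
The following contains Theorem \ref{thm intro thickenings}. It gives a better bound in low degrees when $Z$ has few equations.

\begin{theorem}\label{thm thickenings}
Let $q\geq 0$, $j\geq 1$, and $c=\min\{n-1,\ q+r-1\}$. Then $\lambda$ induces an isomorphism
\[
H^{q}(Z,\C)\simeq\im\bigl(H^{q}_{\dR}(Z_{j+c})\longrightarrow H^{q}_{\dR}(Z_{j})\bigr).
\]
\end{theorem}

\begin{proof}
By \cite{BloomHerrera}, integration gives a left inverse to $\lambda$ on the reduced analytic space underlying $Z$. So $\lambda$ is injective. To find its image we apply Proposition \ref{prop criterion} with $k=j+c$, $\sU=\sJ_{k}$, and $\sV=\sJ_{j}$.

For (a), take a local section $\eta$ of $\sJ_{k}$ with $d\eta\in\sA$. Write $\eta=\eta_{1}+d\eta_{2}$ with $\eta_{1},\eta_{2}\in I^{k}\Om_{X}$. Both $\pi^{*}\eta_{1}$ and $\pi^{*}d\eta_{1}=\pi^{*}d\eta$ lie in $\Om_{Y}(-kG)$. By Lemma \ref{lemma log}(b) we have $\eta_{1}\in\sA$. So $\eta\equiv d\eta_{2}$ modulo $\sA$, and $\sJ_{k}/\sA$ is acyclic.

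For (b), it suffices to choose $s$ with $k-s-\min\{q,n\}=j$. If $c=q+r-1$, take $s=r-1$. Otherwise $c=n-1$, and we take $s=n-1-\min\{q,n\}$. Both choices are allowed in Proposition \ref{prop criterion}.
\end{proof}

\begin{example}
Let $f=x^{4}+y^{5}+xy^{4}$ be Reiffen's example, on a small ball in $\C^{2}$. The curve $V(f)$ is contractible, yet it carries a closed $1$-form that is not exact. By Theorem \ref{thm thickenings}, a closed $1$-form on $V(f)$ is exact if and only if it extends to a closed form on $V(f^{2})$.
\end{example}

\subsection{The Infinitesimal Hodge Filtration.} \text{ }

Let $d_{\rho}$ denote the differentials in the spectral sequence of $F$, whose first page is $E_{1}^{a,q-a}=\HH^{q}(X,F^{a}/F^{a+1})$. We now prove Theorem \ref{thm intro hodge}.

\begin{theorem}\label{thm hodge}
For $q\geq 0$ and $m\geq 1$, a class in $\HH^{q}(X,\Om_{X}/F^{m})$ is topological if and only if it lifts to $\HH^{q}(X,\Om_{X}/F^{m+n})$. Moreover, $d_{\rho}=0$ for all $\rho\geq n+1$.
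\end{theorem}

\begin{proof}
Put $e=\min\{q+1,n\}$, $s=n-e$, and $k=m+s$. We apply Proposition \ref{prop criterion} with $\sU=F^{m+n}=F^{k+e}$ and $\sV=F^{m}=F^{k-s}$. Hypothesis (b) is clear.

In degrees less than $e$ we have $\sU\subseteq I^{k+1}\Om_{X}\subseteq\pi_{*}\sB_{k}$, so $\sU/\sA$ is zero there. In degree $e$, a section of $\sU^{e}=I^{k}\Omega^{e}_{X}$ whose derivative lies in $\sA$ itself lies in $\sA$, by Lemma \ref{lemma log}(b). Thus $\sH^{i}(\sU/\sA)=0$ for $i\leq e$. Since there are no forms of degree greater than $n$, this gives (a). The first assertion follows.

For the second, recall that $w\in\HH^{q}(X,F^{a}/F^{a+1})$ survives to $E_{\rho}$ exactly when it lifts to $\HH^{q}(X,F^{a}/F^{a+\rho})$. Suppose $w$ survives to $E_{n+1}$, and let $M>a$. By the first assertion, the image of $w$ in $\HH^{q}(X,\Om_{X}/F^{a+1})$ is topological. So it lifts to $\HH^{q}(X,\Om_{X}/F^{M})$. This lift vanishes modulo $F^{a}$, and therefore comes from some $u\in\HH^{q}(X,F^{a}/F^{M})$.

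The image of $u$ in $\HH^{q}(X,F^{a}/F^{a+1})$ differs from $w$ by the boundary of a class in $\HH^{q-1}(X,\Om_{X}/F^{a})$. Such boundaries also lift to $\HH^{q}(X,F^{a}/F^{M})$. Hence $w$ lifts to $\HH^{q}(X,F^{a}/F^{M})$ for every $M$, and so survives to every page.
\end{proof}

\begin{cor}\label{cor lci}
Let $Z$ be a local complete intersection in a smooth complex variety $X$ of dimension $n$.
\begin{enumerate}[(a)]
\item The derived Hodge-to-de Rham spectral sequence of $Z$ degenerates at $E_{n+1}$.
\item Suppose $X$ is affine and $Z=\operatorname{Spec}A$. Let $S$ be the periodicity operator on cyclic homology over $\C$. Then the image of $S^{i}\colon HC_{q+2i}(A)\to HC_{q}(A)$ is the same for all $i\geq n$.
\end{enumerate}
\end{cor}

\begin{proof}
For a local complete intersection, the quotients of the derived de Rham complex by its Hodge filtration form the tower $\{\Om_{X}/F^{m}\}$, see VIII.2.2.2 of \cite{Illusie} or \cite{Bhatt}. In the affine case, Feigin and Tsygan \cite{FeiginTsygan} proved that
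\[
HC_{q}(A)\simeq\bigoplus_{m\geq 0}\HH^{2m-q}(X,\Om_{X}/F^{m+1}),
\]
with $S$ induced by the projections in this tower. Both claims now follow from Theorem \ref{thm hodge}.
\end{proof}

\section{Primitives, Jordan Blocks, and Optimality}

\subsection{Primitives with Prescribed Vanishing.} \text{ }

Let $k\geq 1$ and let $\eta$ be a closed $p$-form with coefficients in $\overline{I^{k}}$. Then $\pi^{*}\eta$ lies in $\Omega^{p}_{Y}(-kG)$, and so in $\sB_{k}$ by Lemma \ref{lemma log}(b). Using Remark \ref{remark lambda}(b), it therefore has a class
\[
[\eta]\in\HH^{p}(Y,\sB_{k})\simeq H^{p}(Y,E;\C)\simeq H^{p}(X,Z;\C).
\]

\begin{theorem}\label{thm primitive}
Suppose $X$ is affine or Stein. Let $k\geq 1$, $1\leq p\leq n$, and $c=\min\{n-1,\ p+r-2\}$. If $\eta$ is a closed $p$-form on $X$ with coefficients in $\overline{I^{k}}$ and $[\eta]=0$, then $\eta=d\theta$ for a form $\theta$ on $X$ with coefficients in $I^{k-c}$.
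\end{theorem}

\begin{proof}
Apply Theorem \ref{thm kernel} with $s=\min\{r-1,\ n-p\}$ and $\sA=L^{p}\pi_{*}\sB_{k}$. It shows that the class of $\eta$ vanishes in $\HH^{p}(X,\sA+F^{k-s})$. The terms of this complex are coherent, so its hypercohomology is computed by global sections. Its term in degree $p-1$ is $I^{k-s-p+1}\Omega^{p-1}_{X}$, and $s+p-1=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm intro primitive}]
Replace $I$ by a reduction with $\ell$ generators. This shrinks $I$ and does not change $\overline{I^{k}}$. Let $X$ be a ball about $0$ on which the generators and the form are defined, small enough that $Z$ is contractible. Then $H^{p}(X,Z;\C)=0$, and Theorem \ref{thm primitive} applies with $r=\ell$.
\end{proof}

Moser's method turns this into a determinacy statement along an arbitrary subspace.

\begin{cor}\label{cor moser}
Let $I$ be a nonzero proper ideal of $\sO_{\C^{n},0}$ and let $k\geq 1$. Let $\omega_{0},\omega_{1}$ be two germs of symplectic forms, or two germs of volume forms, which agree modulo $I^{k+n-1}$. Then $\varphi^{*}\omega_{1}=\omega_{0}$ for an automorphism $\varphi$ of $(\C^{n},0)$ that is the identity modulo $I^{k}$.
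\end{cor}

\begin{proof}
By Theorem \ref{thm intro primitive}, $\omega_{1}-\omega_{0}=d\theta$ for a form $\theta$ with coefficients in $I^{k}$. The forms $\omega_{\tau}=\omega_{0}+\tau\,d\theta$, $0\leq\tau\leq 1$, agree at $0$ and so are nondegenerate. Define vector fields $v_{\tau}$ by $\iota_{v_{\tau}}\omega_{\tau}=-\theta$. They vanish at $0$, so their flow $\varphi_{\tau}$ exists near $0$ up to time $1$, and $\varphi_{1}^{*}\omega_{1}=\omega_{0}$.

Let $h$ be a column of generators of $I^{k}$. The coefficients of $v_{\tau}$ are combinations of the entries of $h$. So $h\circ\varphi_{\tau}$ satisfies a linear differential equation in $\tau$, and equals a holomorphic matrix times $h$. The same then holds for $\partial_{\tau}\varphi_{\tau}=v_{\tau}\circ\varphi_{\tau}$. Integrating in $\tau$ shows that $\varphi_{1}$ is the identity modulo $I^{k}$.
\end{proof}

\subsection{Maximal Jordan Blocks.} \text{ }

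Let $n\geq 2$ and let $f\in\sO_{\C^{n},0}$ vanish at $0$ with an isolated critical point there. In this subsection $\Omega^{a}$ denotes germs of holomorphic forms at $0$.

\begin{remark}\label{remark GM}
We need the following facts from \cite{ScherkSteenbrink}.
\begin{enumerate}[(a)]
\item The Brieskorn lattice $H''=\Omega^{n}/df\wedge d\Omega^{n-2}$ embeds in the Gauss--Manin system of $f$, on which $\partial_{t}$ is invertible. We have $t[\omega]=[f\omega]$ and $\partial_{t}^{-1}[d\xi]=[df\wedge\xi]$.
\item Index the $V$-filtration so that $t\partial_{t}-\alpha$ is nilpotent on $\gr_{V}^{\alpha}$. It is separated, and $H''\subseteq V^{>-1}$.
\item The space $H=\bigoplus_{-1<\alpha\leq 0}\gr_{V}^{\alpha}$ is the cohomology of the Milnor fiber in degree $n-1$. The operator $\nu$ equal to $t\partial_{t}-\alpha$ on $\gr_{V}^{\alpha}$ is a nonzero multiple of the logarithm of the unipotent part of the monodromy.
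\item The subspaces
\[
\Phi^{i}=\bigoplus_{-1<\alpha\leq 0}\partial_{t}^{\,n-1-i}\gr_{V}^{\alpha+n-1-i}H''
\]
form the Hodge filtration of a mixed Hodge structure on $H$. Its types $(a,b)$ satisfy $0\leq a,b\leq n-1$, and $\nu$ has type $(-1,-1)$.
\end{enumerate}
\end{remark}

Scherk \cite{Scherk} showed that a Jordan block of size $n$ keeps $f^{n-1}$ out of the Jacobian ideal. The next result is an analogue for primitives.

\begin{prop}\label{prop jordan}
Suppose the monodromy of $f$ has a Jordan block of size $n$. Then there is a polynomial $n$-form $\omega$ such that, for all $j\geq 1$,
\[
f^{j+n-2}\omega\notin d(f^{j}\Omega^{n-1}).
\]
\end{prop}

\begin{proof}
By hypothesis $\nu^{n-1}\neq 0$. In Deligne's splitting of $H$, this operator can be nonzero only on the summand of type $(n-1,n-1)$, which it maps to the summand of type $(0,0)$. So there are $\alpha\in(-1,0]$ and $v\in\Phi^{n-1}\cap\gr_{V}^{\alpha}$ with
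\begin{equation}\label{eqn jordan}
\nu^{i}v\in\Phi^{1}\ \text{ for } 0\leq i\leq n-2,\qquad \nu^{n-1}v\notin\Phi^{1},\qquad \nu^{n}v=0.
\end{equation}
Choose $\omega$ such that $[\omega]$ lies in $V^{\alpha}$ and has symbol $v$. Forms vanishing to high order at $0$ lie in $df\wedge\Omega^{n-1}$, so their classes lie in $\partial_{t}^{-1}H''\subseteq V^{>0}$. We may therefore take $\omega$ to be polynomial.

Put $k=j+n-2$ and suppose that $f^{k}\omega=d(f^{j}\xi)$. By Remark \ref{remark GM}(a),
\[
t^{k}[\omega]=(t^{j}+jt^{j-1}\partial_{t}^{-1})[d\xi]=\partial_{t}t^{j}\partial_{t}^{-1}[d\xi].
\]
For $\beta>-1$ the operator $\partial_{t}t^{j}\partial_{t}^{-1}$ maps $\gr_{V}^{\beta}$ injectively to $\gr_{V}^{\beta+j}$. So $[d\xi]$ lies in $V^{\alpha+n-2}$, and its symbol $v'$ satisfies $\partial_{t}t^{j}\partial_{t}^{-1}v'=t^{k}v$.

Write $\Theta=\partial_{t}t$. From $\partial_{t}^{-1}t^{k}v=t^{k+1}(\Theta+k)^{-1}v$ we get $\partial_{t}^{-1}v'=t^{n-1}(\Theta+k)^{-1}v$. Applying $\partial_{t}^{n-1}$ gives
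\[
\partial_{t}^{n-2}v'=Q(\Theta)v,\qquad\text{where}\quad Q(x)=\frac{x(x+1)\cdots(x+n-2)}{x+k}.
\]
The left side lies in $\Phi^{1}$ by Remark \ref{remark GM}(d). Since $k\geq n-1$, the function $Q$ is a polynomial of degree $n-2$ plus a nonzero multiple of $1/(x+k)$. On $\gr_{V}^{\alpha}$ we have $\Theta=\alpha+1+\nu$. So in the expansion of $Q(\Theta)$ in powers of $\nu$, the coefficient of $\nu^{n-1}$ is nonzero. By \eqref{eqn jordan} it follows that $Q(\Theta)v\notin\Phi^{1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm intro sharp}]
Malgrange \cite{Malgrange} showed that the monodromy at $0$ of
\[
f=(x_{1}\cdots x_{n})^{2}+x_{1}^{2n+2}+\cdots+x_{n}^{2n+2}
\]
has a Jordan block of size $n$. Let $X=\C^{n}$, in either category, and let $I=(f)$. Proposition \ref{prop jordan} says that $n-1$ cannot be replaced by $n-2$ in Theorem \ref{thm intro primitive}.

Now write $f^{n-1}\omega=d\theta$ with $\theta$ polynomial. Then $\theta$ defines classes
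\[
u\in H^{n-1}_{\dR}(Z_{n-1})\qquad\text{and}\qquad u'\in\HH^{n-1}(X,\Om_{X}/F^{2n-1}).
\]
Suppose that the image of $u$ in $H^{n-1}_{\dR}(Z)$, or that of $u'$ in $\HH^{n-1}(X,\Om_{X}/F^{n})$, is topological. Since $n-1>0$, this image vanishes on a small ball about $0$. In both cases we get $\theta\in f\Omega^{n-1}+d\Omega^{n-2}$. Then $f^{n-1}\omega\in d(f\Omega^{n-1})$, contrary to Proposition \ref{prop jordan}. So Theorem \ref{thm intro thickenings} and the first part of Theorem \ref{thm intro hodge} are optimal.

Finally, suppose that $d_{n}=0$, so that $d_{\rho}=0$ for all $\rho\geq n$. For $a\leq n-1$, the symbol of a class in $\HH^{n-1}(X,F^{a}/F^{2n-1})$ survives to $E_{n}$. It is therefore the symbol of a class in $\HH^{n-1}(X,F^{a}/F^{2n})$. Subtract such classes from $u'$ for $a=0,\dots,n-1$ in turn. This shows that the image of $u'$ modulo $F^{n}$ lifts to $\HH^{n-1}(X,\Om_{X}/F^{2n})$. By Theorem \ref{thm hodge} it is topological, which we have just excluded.
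\end{proof}

\begin{remark}
For principal ideals, Theorem \ref{thm intro primitive} loses only $p-1$ on $p$-forms, whatever the dimension. This is optimal for each $2\leq p\leq n$. Take $f$ and $\omega$ as above in $p$ variables and pull them back to $\C^{n}$. A better primitive would restrict to one on $\C^{p}\times\{0\}$.
\end{remark}

\appendix

\section{Filtered Complexes}

The following lemma is used in Step 2 of the proof of Theorem \ref{thm kernel}. The truncation in its proof is one step of Deligne's d\'ecalage, cf.\ 1.3.3 of \cite{Deligne}.

\begin{lemma}\label{lemma filtered}
Let $C$ and $C'$ be bounded complexes of abelian sheaves on a topological space $X$, each with a finite decreasing filtration $L$ by subcomplexes. Let $\chi\colon C\to C'$ be a filtered morphism and let $q\in\mathbb{Z}$. Suppose that for every $a$:
\begin{enumerate}[(a)]
\item $\sH^{i}(\gr_{L}^{a}C')=0$ for $i<a$;
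\item $H^{q-i}(X,\sH^{i}(\gr_{L}^{a}C))=0$ for $i\geq a$.
\end{enumerate}
Then $\chi$ induces the zero map $\HH^{q}(X,C)\to\HH^{q}(X,C')$.
\end{lemma}

\begin{proof}
Define a subcomplex $TC\subseteq C$ by
\[
(TC)^{i}=\{u\in L^{i+1}C^{i}\mid du\in L^{i+2}C^{i+1}\},
\]
and define $TC'$ likewise. Then $\chi(TC)\subseteq TC'$. In degree $i$, the subcomplex $\gr_{L}^{a}TC\subseteq\gr_{L}^{a}C$ is everything if $i\leq a-2$, the kernel of the differential if $i=a-1$, and zero if $i\geq a$. So it is the canonical truncation $\tau_{\leq a-1}\gr_{L}^{a}C$. The same holds for $C'$.

By (a), the complex $TC'$ is acyclic, and so $\HH^{q}(X,C')=\HH^{q}(X,C'/TC')$. The cohomology sheaves of $\gr_{L}^{a}(C/TC)$ are the $\sH^{i}(\gr_{L}^{a}C)$ with $i\geq a$. So (b) gives $\HH^{q}(X,C/TC)=0$. The map $C\to C'/TC'$ factors through $C/TC$, and the claim follows.
\end{proof}

\section{List of Symbols}

\begin{itemize}
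\item $Z_{k}$ is the subspace defined by $I^{k}$, and $\Om_{X}/\sJ_{k}$ is its de Rham complex;
\item $F^{m}=I^{m-\bullet}\Om_{X}$ is the infinitesimal Hodge filtration, and $L$ is the filtration by form degree;
\item $g\colon\sE\to I$ is a surjection from a vector bundle of rank $r$;
\item $\pi\colon Y\to X$ is a principalization, with $I\sO_{Y}=\sO_{Y}(-G)$ and $E=G_{\mathrm{red}}$;
\item $\sB_{k}=\Om_{Y}(\log E)(-kG-E)$;
\item $\sK$ is the resolution by currents or the Cousin resolution, and $\Tr$ is the trace of Proposition \ref{prop trace};
\item $R^{m}_{X}$ is the Koszul--de Rham complex of Definition \ref{def R}, and $\sS\subseteq R^{m}_{Y}$ is the subcomplex of Definition \ref{def S};
\item $\lambda$ is the map from singular cohomology whose image consists of the topological classes.
\end{itemize}

\end{document}
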